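\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Mbar}{{\overline{M}}}
\newcommand{\p}{\partial}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\FZ}{\mathrm{FZ}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\codim}{\operatorname{codim}}

\title{Asymptotic completeness of the Faber--Zagier equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic form of the Faber--Zagier conjecture for tautological
equations on $\Mbar_g$. Suppose that $g\to\infty$ and that $d/g$ tends to a
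limit strictly between $1/3$ and $2/3$. Then, modulo tautological boundary
classes, the Faber--Zagier relations span a proportion tending to one of all
tautological equations of codimension $d$. The proof builds test classes from
commuting double ramification operators, whose spectrum is invariant under
Givental's upper triangular group.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

A tautological equation on $\Mbar_g$ has the form $r+r'=0$, where $r$ is a
polynomial in the $\kappa$-classes and $r'$ lies in the span
$R^*(\p\Mbar_g)$ of the decorated boundary strata. We call $r$ its
\emph{interior part}. In \cite{Lee}, Y.-P.~Lee proposed to determine the
tautological equations through their invariance under Givental's loop group.
As one application, he and Arcara \cite{AL} showed that no nonzero interior
part occurs in codimension $d\le g/3$. The present paper counts the interior
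parts in the range $g/3<d<2g/3$.

The known interior parts are the Faber--Zagier relations. Pandharipande and
Pixton proved these relations and conjectured that they give all relations in
$R^*(M_g)$ \cite{PP}. The conjecture is known for $d\le g/3$ \cite{Bo}, for
$g\le 23$ by Faber's computations, and for $g=25$ by recent work of Pixton;
see \cite{Pi} for its status. Its analogue for the cohomology of
$\Mbar_{g,n}$ is false \cite{CKP}. The usual way to exclude a relation is
Faber's pairing with $\lambda_g\lambda_{g-1}$. That pairing has rank at most
$p(g-2-d)$, where $p$ is the partition function, so it detects little once
$d>g/2$.

Let $a(n)$ be the number of partitions of $n$ with no part equal to
$5,8,11,\dots$. The list of Faber--Zagier relations in codimension $d$ has
$a(3d-g-1)$ entries. Our main result (Theorem~\ref{t:main}) says that their
span, and also the space of \emph{all} interior parts, has dimension
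\begin{equation}\label{e:main}
 a(3d-g-1)+O\Bigl(g^8\,e^{\pi\sqrt{(5d-2g)_+/3}}\Bigr).
\end{equation}
Here $h_+=\max(h,0)$. When $d/g$ tends to a limit in $(1/3,2/3)$, the error
is smaller than the main term by a factor $e^{-c\sqrt g}$ with $c>0$.
Throughout this range, therefore, \emph{almost all tautological equations are
Faber--Zagier relations modulo the boundary}.

This falls short of the full conjecture in two respects. The error term is not
shown to vanish. Also, we treat the ring $R^*(\Mbar_g)/R^*(\p\Mbar_g)$ of
\cite{Lee, AL}, which surjects onto $R^*(M_g)$ and is only conjectured to
equal it.

To exclude equations one needs test classes orthogonal to the boundary. Pixton
\cite{Pi} found one in genus $25$ by a computer search. Ours come from
axiomatic Gromov--Witten theory. In a semisimple theory, the classes
$\lambda_g\DR_g(1,-1)$ define commuting matrices which depend on a parameter
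counting the genus. These matrices are the linear part of Buryak's hierarchy
\cite{Bu}. Their eigenvalues are dispersion relations in the sense of
\cite{ArL}, and their traces are the necklace classes which Blot, Shadrin and
Singh \cite{BSS} related to Faber's pairing. Our additional step is to
\emph{differentiate} the eigenvalues by a tautological operation. This
produces enough classes to reach $2g/3$. It also introduces one non-invariant
series $\sigma$, which is then eliminated by a dimension count.

Section~\ref{s:1} recalls the Faber--Zagier relations and Givental's action,
and Section~\ref{s:2} constructs the test classes. Sections~\ref{s:3}
and~\ref{s:4} study them near the Faber--Zagier series. The series $\sigma$ is
eliminated in Section~\ref{s:5}, and the main theorem is proved in
Section~\ref{s:6}. One explicit calculation is left to the Appendix.

\section{Tautological equations and axiomatic theories}\label{s:1}

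\subsection{The Faber--Zagier relations}
All coefficients are complex. The $\kappa$-classes are those of
Arbarello--Cornalba, which are additive under gluing. Put
$\kappa(x)=\sum_{a\ge1}x_a\kappa_a$, with $\deg x_a=a$. We identify
$\CC[x]_d$ with the dual of $\CC[\kappa_1,\kappa_2,\dots]_d$ by letting $P$
take the value $P(x)$ on $e^{\kappa(x)}$.

\begin{definition}
Let $J^d_g\subset\CC[\kappa]_d$ consist of those $r$ such that, for some
$r'\in R^d(\p\Mbar_g)$, the class $r+r'$ pairs to zero with every
tautological class on $\Mbar_g$.
\end{definition}

Thus $J^d_g$ contains the interior part of every tautological equation, in
Chow or in cohomology. Define
\[
 \mathsf A(z)=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}\Bigl(\frac z{24}\Bigr)^i,
 \qquad
 \mathsf B(z)=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}\,\frac{6i+1}{6i-1}
 \Bigl(\frac z{24}\Bigr)^i .
\]
Take variables $s_j$ of weight $j$, for $j\ge1$ and $j\not\equiv2 \pmod 3$,
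and define $x(s)$ by
\begin{equation}\label{e:fz}
\begin{split}
 (1-s_1)\,e^{-\sum x_a(s)z^a}
 ={}&(1+s_3z+s_6z^2+\cdots)\,\mathsf A\\
 &+(s_1+s_4z+s_7z^2+\cdots)\,\mathsf B .
\end{split}
\end{equation}
Consider the codimension $d$ part of $(1-s_1)^{2-2g}e^{\kappa(x(s))}$. The
\emph{Faber--Zagier relations} are its coefficients at the monomials in $s$ of
weight $j$, where $j\le 3d-g-1$ and $j\equiv 3d-g-1\pmod 2$. Let $\FZ^d_g$ be
their span. These relations extend to tautological equations on $\Mbar_g$
\cite{PPZ, Ja}, so $\FZ^d_g\subset J^d_g$.

\subsection{Semisimple theories}
Let $H$ have an orthonormal basis $\{e_i\}$. For each $i$ choose a number
$u_i$ and a sequence $x^i$. Put
\[
 \omega_{g,n}(e_i,\dots,e_i)=u_i^{2g-2+n}e^{\kappa(x^i)},
\]
and let $\omega$ vanish on mixed insertions. Let $R(z)=1+O(z)$ satisfy
$R(z)R(-z)^T=1$. Givental's action \cite{Gi} defines $\Omega=R\omega$ as a sum
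over stable graphs, with $\omega$ at the vertices, $R^{-1}(\psi)$ at the legs,
and
\[
 \frac{1-R^{-1}(\psi)R^{-1}(\psi')^T}{\psi+\psi'}
\]
at the edges. The classes $\Omega_{g,n}$ satisfy the gluing axioms of a
cohomological field theory \cite[\S2]{PPZ}. No unit axiom will be used.

\begin{lemma}\label{l:detect}
Let $Z$ be a tautological class on $\Mbar_g$ and let $P\in\CC[x]_d$. Suppose
that
\[
 \int Z\cdot\Omega_{g,0}=\sum_i u_i^{2g-2}P(x^i)
\]
for every theory as above in which the $u_i^2$ are distinct and nonzero. Then
$P$ annihilates $J^d_g$.
\end{lemma}

\begin{proof}
Both sides are polynomial in $u$, so the identity holds for all $u$. Taking
$R=1$ gives $\int Ze^{\kappa(x)}=P(x)$. Hence, for every $R$, the graphs with
at least one edge contribute zero in total. It suffices to deduce that $Z$ is
orthogonal to each decorated boundary stratum.

First, any polynomial matrix $E$ with $E(z,w)^T=E(w,z)$ can serve as the edge
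term. Put $G=1-(z+w)E$ and $A_1(z)=G(z,0)$. The symmetric tensor
$G(z,w)-A_1(z)A_1(w)^T$ vanishes when $zw=0$. It is therefore of the form
$A_2(z)A_2(w)^T$, where $A_2$ is rectangular and $A_2(0)=0$. The matrix
$A=(A_1\ A_2)$ satisfies $A(z)A(w)^T=G(z,w)$, and so $A(z)A(-z)^T=1$.
By Gram--Schmidt over $\CC[[z]]$, its rows extend to a matrix $R^{-1}$ of the
required kind on a larger space. Set $u_i=0$ for the new indices, so that they
occur at no vertex.

Now fix a decorated stable graph $\Gamma$ with at least one edge, and use its
vertices as the indices. An edge $\epsilon$ which joins $i$ to $i'$ and
carries $\psi^a\psi'^b$ defines the symmetrization $E_\epsilon$ of
$z^ae_i\otimes w^be_{i'}$. Take $E=\sum t_\epsilon E_\epsilon$. Extract the
coefficient of $\prod t_\epsilon\prod u_i^{2g_i-2+n_i}$ and of the monomial in
the $x^i$ given by the $\kappa$-decoration of $\Gamma$. Every index occurs in
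each contributing graph. The result is thus a positive multiple of the class
of $\Gamma$, plus classes of graphs with more vertices. Descending induction
on the number of vertices finishes the proof.
\end{proof}

\section{Double ramification operators}\label{s:2}

\subsection{Preliminaries}
Let $b_g=\lambda_g\DR_g(1,-1,0,\dots,0)\in H^*(\Mbar_{g,n})$. For $g\ge1$ this
class is pulled back from $\Mbar_{g,2}$, where it has dimension $g-1$. Recall
that $\lambda_g$ vanishes on the nonseparating boundary. On compact type,
\begin{gather*}
 \DR_g(a)=\frac{\theta(a)^g}{g!},\qquad \theta(a)^{g+1}=0,\\
 \theta(a)=\frac12\sum_i a_i^2\psi_i-\frac12\sum_\delta a_\delta^2\,\delta .
\end{gather*}
Here $\delta$ runs over the separating divisors, and $a_\delta$ is the sum of
the $a_i$ on one side \cite{Ha, CGJZ}. In particular $b_g$ is tautological and
symmetric in the markings $1,2$. It restricts to $b_{g_1}\otimes b_{g_2}$ on a
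divisor separating $1$ from $2$. On every other boundary divisor of
$\Mbar_{g,2}$ it restricts to zero.

Differentiate $\theta(a)^{g+1}=0$ at $(1,-1,0,\dots)$ in the direction
$(1,0,-1,0,\dots)$. This gives
\begin{equation}\label{e:psi}
 \psi_1b_g=\sum_{1|23}\delta\cdot b_g ,
\end{equation}
summed over the divisors separating $1$ from both $2$ and $3$. On
$\Mbar_{g,4}$, exchange $3$ and $4$ and subtract:
\begin{equation}\label{e:comm}
 \sum_{13|24}\delta\cdot b_g=\sum_{14|23}\delta\cdot b_g .
\end{equation}

Write $B=\sum_{g\ge1}b_g$ for the sum of the two-pointed classes, and let
$\circ$ denote gluing in a chain. For $a\ge0$, multiply \eqref{e:psi} on
$\Mbar_{g,3}$ by $\psi_3^{a+1}$ and forget the third marking. Together with
the symmetric identity, we obtain
\begin{equation}\label{e:psi2}
 \psi_1\kappa_aB=B\circ\kappa_aB,\qquad \psi_2\kappa_aB=\kappa_aB\circ B .
\end{equation}

\begin{lemma}\label{l:neck}
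Let $B_i=\kappa_{a_i}B$ for $i\in\mathbb Z/n$, where $n\ge1$ and $a_i\ge0$.
The class obtained by gluing $B_1,\dots,B_n$ in a cycle restricts to zero on
every boundary divisor.
\end{lemma}

\begin{proof}
We use the excess intersection formula \cite[Appendix A]{GrP}. The node of the
divisor is either an edge of the cycle, weighted by $-\psi-\psi'$, or a new
node inside a vertex. A new node contributes only if it separates the two
markings of that vertex. In both cases, cutting at the node leaves a chain,
which occurs with both orientations. The $i$-th vertex contributes
\[
 B\circ B_{i+1}\circ\dots\circ B_i+B_i\circ\dots\circ B_{i-1}\circ B .
\]
By \eqref{e:psi2}, the edge between $i$ and $i+1$ contributes
\[
 -B\circ B_{i+1}\circ\dots\circ B_i-B_{i+1}\circ\dots\circ B_i\circ B .
\]
The sum over $i$ is zero.
\end{proof}

\subsection{The rank one theory}
Put $c_a=1/(4^a(2a+1)!!)$. To a series $A=\sum A_az^a$ associate
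$\widehat A=\sum c_aA_aX^{a+1/2}$. Multiplication by $z$ then corresponds to
$I=\frac18\int_0^XdX$. Take
\[
 A=e^{-\sum x_az^a},\qquad q=\widehat A,\qquad K=q^2,
\]
and solve for $X=K+O(K^2)$. The coefficient of $K^{a+1}$ in $X$ is homogeneous
of degree $a$ and contains the term $2c_ax_a$. Hence every series $K+O(K^2)$
comes from a unique $x$.

For an arbitrary $X\in\CC[[K]]$ and $l\ge0$, define
\begin{equation}\label{e:f}
 f_l=\frac{(2l+1)!!}{2^l\,l!}\,q^{-2l-1}
 \int_0^q\bigl(X(q^2)-X(v^2)\bigr)^l\,dv\ \in\CC[[K]].
\end{equation}
If $X$ comes from $x$, then $I^lq=c_lq^{2l+1}f_l$ and $f_l=1+O(K)$.

\begin{lemma}\label{l:rank1}
For $l\ge1$,
\[
 \sum_{g\ge1}K^g\int_{\Mbar_{g,2}}\kappa_{l-1}b_g\,e^{\kappa(x)}=c_lK^lf_l .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:neck} with $n=1$ and $a_1=0$, integration of
$\kappa$-polynomials against $b_g$ factors through $R^{g-1}(M_{g+1})$. Let
$\pi$ forget $n$ points. In that group Faber's formula \cite{Fa}, proved in
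\cite{GeP, Gi}, reads
\[
 \pi_*\prod_{i=1}^n\psi_i^{a_i+1}
 =\frac{(2g+n-1)!\,(2g-1)!!}{(2g)!\prod(2a_i+1)!!}\,\kappa_{g-1},
 \qquad \sum a_i=g-1 .
\]
Also $\int\kappa_{g-1}b_g=c_g$ by \cite[Proposition 3.1]{BSS}. Now use the
standard expansion
\[
 e^{\kappa(x)}=\sum_n\frac1{n!}\,\pi_*\prod_{i=1}^n\psi_i\bigl(1-A(\psi_i)\bigr).
\]
The binomial series and Lagrange inversion give
\[
 \int b_g\,e^{\kappa(x)}
 =\frac{[X^{g-1}]\bigl(\sum c_aA_aX^a\bigr)^{-2g}}{8g(2g+1)}
 =\frac{[K^g]X}{8(2g+1)} .
\]
So $S=\sum K^g\int b_ge^{\kappa(x)}$ satisfies $qS=qX/8-Iq$. At fixed $X$ we
have $\p q/\p x_a=-I^aq$. At fixed $q$ this yields
$q\,\p S/\p x_{l-1}=I^lq$, which is the claim for $l\ge2$. For $l=1$ we have
$\kappa_0=2g$ and $q^2\,dS/dq=qX/8-qS=Iq$.
\end{proof}

\subsection{Test classes}

\begin{definition}
Let $\cQ$ be the polynomial algebra on the symbols $D^n\sigma$ and $D^nf_l$,
for $n\ge0$ and $l\ge1$, with the evident derivation $D$. Give these symbols
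the \emph{costs} $n+1$ and $n+l$. Let $\cQ_m$ be the homogeneous part of cost
$m$.
\end{definition}

An element of $\cQ$ has a value at any pair $(X,\sigma)$ of power series in
$K$, given by \eqref{e:f} and
\[
 D=\sigma K\frac d{dK}.
\]
Unless another pair is specified, $X$ comes from the variables $x$, and
$\sigma=\exp\sum_{a\ge1}y_aK^a$ for new variables $y_a$ of degree $a$. The
value then lies in the ring
\[
 \Lambda=\Bigl\{\,\sum_{e\ge0}K^e\phi_e\ :\ \phi_e\in\CC[x,y]_e\Bigr\}.
\]

\begin{theorem}\label{t:test}
Let $Q\in\cQ_m$ with $m\ge1$, and let $g=m+d+1$. If the coefficient $\phi_d$
of $Q$ does not involve $y$, then it annihilates $J^d_g$.
\end{theorem}

\begin{proof}
Take a theory $\Omega$ in which the $u_i^2$ are distinct and nonzero.
Integration against $\Omega$ turns a two-pointed class into a matrix. For
$v\in H$ define
\begin{align*}
 M_v&=\sum_{g\ge0}K^g\int_{\Mbar_{g,3}}b_g\,\Omega(\cdot,\cdot,v),\\
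 F_l&=c_l^{-1}\sum_{g\ge l}K^{g-l}
   \int_{\Mbar_{g,2}}\kappa_{l-1}b_g\,\Omega(\cdot,\cdot).
\end{align*}
The symmetric matrices $M_v$ commute by \eqref{e:comm}. They also commute with
$F_l$, as one sees by multiplying \eqref{e:comm} by $\psi_4^l$ and forgetting
the fourth marking. At $K=0$ they have simple joint spectrum. So there are
orthogonal projectors $\Pi_i$ of rank one over $\CC[[K]]$ which diagonalize
all these matrices. Write $M_v=\sum\chi_i(v)\Pi_i$.

By Lemma~\ref{l:neck}, the trace of any product of the $F_l$ is independent of
$R$. Hence so is their joint spectrum. Since
$F_1(0)=\operatorname{diag}(u_i^2)$, the labels agree with those for $R=1$.
Lemma~\ref{l:rank1} now gives
\begin{equation}\label{e:eig}
 F_l=\sum_iu_i^{2l}f_l(x^i;u_i^2K)\,\Pi_i .
\end{equation}

Next we differentiate the eigenvalues. For $g\ge1$, push the class $b_g$ on
$\Mbar_{g,3}$ forward by forgetting the \emph{second} marking. Let $C_g$ be
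the resulting matrix, with input at the third marking, and put
$C=1+\sum_{g\ge1}K^gC_g$. Forgetting the second marking in \eqref{e:comm}
gives $M_vCw=M_wCv$. It follows that $Cv=\sum\chi_i(v)\varepsilon_i$, with
$\varepsilon_i$ in the image of $\Pi_i$ and $\varepsilon_i(0)=e_i/u_i$. The
$\varepsilon_i$ form an orthogonal basis, whose dual basis is
$\chi_i\circ C^{-1}$. Therefore, for any matrix $F$,
\[
 \Av(F):=\sum_a M_{C^{-1}e_a}\,F\,M_{C^{-1}e_a}
 =\sum_i\sigma_i\,\Pi_iF\Pi_i,\qquad
 \sigma_i=\frac1{\langle\varepsilon_i,\varepsilon_i\rangle}.
\]
We have $\Pi_i\,(d\Pi_{i'}/dK)\,\Pi_i=0$ for all $i,i'$. Hence
\[
 \Av(1)=\sum\sigma_i\Pi_i,\qquad
 \Av\Bigl(K\frac d{dK}\sum h_i\Pi_i\Bigr)=\sum\sigma_iK\frac{dh_i}{dK}\,\Pi_i .
\]
Since $\sigma_i(0)=u_i^2$, there is a sequence $y^i$ with
$\sigma_i=u_i^2\sigma(y^i;u_i^2K)$.

In $Q$, replace $f_l$ by $F_l$, $\sigma$ by $\Av(1)$, and $D$ by
$\Av\circ K\,d/dK$. By \eqref{e:eig}, the resulting matrix has the eigenvalues
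$u_i^{2m}Q(x^i,y^i;u_i^2K)$. The coefficient of $K^d$ in its trace is
\[
 \sum_iu_i^{2g-2}\phi_d(x^i).
\]
On the other hand, after expanding $C^{-1}$ as a geometric series, this
coefficient is a finite sum of contractions of integrals of $\Omega$. By the
gluing axioms it equals $\int Z\cdot\Omega_{g,0}$ for a tautological class $Z$
independent of $\Omega$. The genus is indeed $m+d+1$, since each $\Av$ and the
final trace add one loop. Lemma~\ref{l:detect} applies.
\end{proof}

\section{The Faber--Zagier point}\label{s:3}

\subsection{Trigonometric form}
Consider the pair $(X,\sigma)$ given by
\begin{equation}\label{e:point}
 q=\sin t,\qquad X=\tfrac29(1-\cos3t),\qquad \sigma=\cos t=\sqrt{1-K}.
\end{equation}
Let $(\bar x,\bar y)$ be its coordinates. The classical expansion
\[
 \frac{\sin nt}n=\sqrt X\;{}_2F_1\bigl(\tfrac12-\tfrac n3,\tfrac12+\tfrac n3;
 \tfrac32;\tfrac94X\bigr)
\]
shows that $\widehat{\mathsf A}=\sin t$ and
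$\widehat{\mathsf B}=-\frac12\sin2t$. Thus $\bar x$ is the point $s=0$ of the
family \eqref{e:fz}. In particular $\bar x_1=-5/2\ne0$.

We record a first order variation $\delta X$ at fixed $K$ by the even series
\[
 \gamma(t)=\cos t\cdot\delta X .
\]

\begin{definition}
Let $x(s)$ be a formal family with $x(0)=\bar x$. Suppose it has one parameter
$s_j$ of each weight $j\ge1$, except possibly for $j\equiv2\pmod3$. The family
is \emph{admissible} if the variation in each direction $s_j$ has the
following form: $\gamma$ is a combination of the $\cos nt$ with
$1\le n\le j+4$ and $3\nmid n$, and $\cos(j+4)t$ occurs whenever
$j\not\equiv2\pmod3$.
\end{definition}

The family \eqref{e:fz} is admissible. At fixed $X$, the directions $s_{3i}$
and $s_{3i+1}$ change $q$ by $I^i\sin t$ and $-\frac12I^i\sin2t$, with an
extra term $\sin t$ in the case of $s_1$. The claim follows from
$\gamma=-\frac23\sin3t\cdot\delta q$ and
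\[
 I\sin nt=\frac1{24}\Bigl(\frac{\sin(n-3)t}{n-3}-\frac{\sin(n+3)t}{n+3}\Bigr).
\]

\subsection{Independence}
For $k\ge2$ put $j_k=\lfloor3(k-1)/2\rfloor$. These numbers
$1,3,4,6,7,\dots$ are the positive integers not congruent to $2$ modulo $3$.
From now on $\mu$ denotes a partition with all parts at least $2$, and
$j(\mu)=\sum j_{\mu_i}$. Define
\[
 \cP_k=\prod_{\substack{1\le n\le j_k+3\\ 3\nmid n}}(\p_t^2+n^2),
 \qquad L_k=(\cP_k\gamma)(0).
\]
The operator $\cP_k$ has order $2k+2$. So $L_k$ is a linear form in
$\delta x_1,\dots,\delta x_k$ in which $\delta x_k$ occurs. The Euler
variation $\delta x_a=a\bar x_a$ has $\delta X=K\,dX/dK-X$. Its $\gamma$ is a
combination of $\cos t$, $\cos2t$ and $\cos4t$, so $L_k$ vanishes on it.
Consequently $L_k$ is the differential at $\bar x$ of a polynomial
$\tilde L_k\in\CC[x]_k$ with $\tilde L_k(\bar x)=0$.

\begin{lemma}\label{l:indep}
Let $x(s)$ be admissible, and let $u(s)$ be a series with $u(0)=1$. The
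functionals
\[
 P\mapsto\text{the coefficient of }\prod_is_{j_{\mu_i}}\text{ in }u(s)P(x(s)),
 \qquad|\mu|\le d,
\]
are linearly independent on $\CC[x]_d$.
\end{lemma}

\begin{proof}
The linear part of $\tilde L_k(x(s))$ is a nonzero multiple of $s_{j_k}$ plus
variables of higher weight. Evaluate the functionals on the polynomials
$x_1^{d-|\mu|}\prod\tilde L_{\mu_i}$. Order the $\mu$ by length and then by
$j(\mu)$. The matrix is triangular with nonzero diagonal.
\end{proof}

\subsection{Potentials in one variable}
A second family is better adapted to $\cQ$. Put
\[
 W(v)=v^2+v^3/\sqrt3+\sum_{j\ge1}s_jv^{j+3}.
\]
There is a unique series $\eta=O(K)$ with $W(\eta+q)=W(\eta-q)$. Let $X$ be
this common value, and let $x^W(s)$ be its coordinates. Set
\[
 w_i=\frac{W^{(i)}(\eta)}{i!},\qquad \sigma=\sum_{i\ge0}(i+1)w_{2i+2}K^i .
\]

At $s=0$, the substitution $v=(2\cos\varphi-1)/\sqrt3$ gives
$W=\frac29(1+\cos3\varphi)$. The points $\eta\pm q$ correspond to
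$\varphi=\pi/3\mp t$, and we recover \eqref{e:point}, with $w_2=\cos t$.
Moreover
\[
 \int_0^qX\,dq=\frac12\int_{\eta-q}^{\eta+q}W\,dv .
\]
The variation of the right side in the direction $s_j$ is the difference of
the values of $v^{j+4}/(2j+8)$ at the endpoints. For $\cos n\varphi$ this
difference is $2\sin(n\pi/3)\sin nt$. Hence $x^W$ is admissible.

Let $F^n_e\subset\CC[x]_e$ consist of those $P$ for which all monomials of
$P(x^W(s))$ have weight at least $n$. Lemma~\ref{l:indep} gives
\begin{equation}\label{e:beta}
 \codim F^n_e\ \ge\ \beta(n,e):=\#\{\mu:\ |\mu|\le e,\ j(\mu)<n\}.
\end{equation}

\begin{lemma}\label{l:reg}
Let $Q\in\cQ_m$.
\begin{enumerate}
\item[(a)] The value of $Q$ at \eqref{e:point} lies in the space $\cO_m$ of
polynomials in $\sigma=\cos t$ of degree at most $m$ and of the parity of $m$.
\end{enumerate}
Suppose further that $Q=K^e\phi_e+\dots+K^d\phi_d+O(K^{d+1})$, where
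$\phi_e,\dots,\phi_d$ do not involve $y$.
\begin{enumerate}
\item[(b)] We have $\phi_e\in F_e^{2e-m}$.
\item[(c)] Let $j=2e-m+1$. If $\phi_e\in F^j_e$, then $\phi_d\in F^j_d$, and
the weight $j$ part of $\phi_d(x^W)$ is that of $\phi_e(x^W)$ times the
nonzero number $[K^{d-e}]\sqrt{1-K}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation for $\eta$ is $\sum_{i\ge0}w_{2i+1}K^i=0$. This equation and its
derivative give
\begin{gather*}
 X-W(\eta+v)=\sum_{i\ge1}(w_{2i}+w_{2i+1}v)(K^i-v^{2i}),\\
 Dw_n=-\frac{n+1}2\,w_{n+1}\sum_{i\ge1}i\,w_{2i+1}K^i .
\end{gather*}
The integral in \eqref{e:f} equals $\frac12\int_{-q}^q(X-W(\eta+v))^l\,dv$.
So the value of $Q$ on this family has the form
$\sum_{e'}K^{e'}P_{e'}(w_2,w_3,\dots)$. Each monomial $\prod w_i$ of $P_{e'}$
has $m$ factors and satisfies $\sum(i-2)=2e'$. Setting $s=0$ proves (a).

These two conditions determine the exponents of $w_2$ and $w_3$ from the
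others. At $K=0$ we have $w_2=1$, $w_3=1/\sqrt3$ and $w_{j+3}=s_j$. Under the
further hypothesis, therefore, $P_{e'}=0$ for $e'<e$, and $P_e$ specializes to
$\phi_e(x^W)$.

For $i\ge3$, the part of $w_i$ of lowest weight is its value at $K=0$, of
weight $i-3$. For $w_2$ it is $\sqrt{1-K}$. A monomial of $P_{e'}$ with
exactly $r$ factors $w_2$ thus begins in weight $2e'-m+r$. This proves (b).
In (c), the polynomial $P_e$ has no monomial with $r=0$. The terms of weight
at most $j$ then come only from $e'=e$ and $r=1$, and their dependence on $K$
is $K^e\sqrt{1-K}$.
\end{proof}

The same formulas give the following values at \eqref{e:point}:
\begin{equation}\label{e:values}
 f_1=\sigma,\qquad Df_1=-K/2,\qquad f_2=\sigma^2+K/21 .
\end{equation}

\section{Leading monomials}\label{s:4}

We use the coordinates $x_1$ and
\[
 \xi_k=x_k-\bar x_k(x_1/\bar x_1)^k\quad(k\ge2),\qquad
 \zeta_i=y_i-\bar y_i(x_1/\bar x_1)^i\quad(i\ge1).
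\]
A homogeneous polynomial vanishes at $(\bar x,\bar y)$ exactly when it lies in
the ideal generated by the $\xi_k$ and $\zeta_i$. Monomials are written
$x_1^b\xi_\mu\zeta_\nu$, where $\nu$ is any partition. Its length is
$\ell(\nu)$.

The \emph{leading monomial} of an element of $\Lambda$ is chosen as follows.
Take the monomials with the fewest factors $\xi$ and $\zeta$. Among these take
those of least degree. Break ties lexicographically, with
\[
 \dots>\zeta_2>\zeta_1>\dots>\xi_3>\xi_2>x_1 .
\]
Leading monomials are multiplicative. They need not occur at the lowest power
of $K$.

\begin{proposition}\label{p:gen}
The following are leading monomials of elements of $\cQ$ of the stated costs.
\[
\begin{array}{c|ccccc}
 \text{monomial}&1&x_1&\zeta_i&x_1\zeta_i&\xi_k\\ \hline
 \text{cost}&1&2&i&i+1&2k-j_k
\end{array}
\]
\end{proposition}

\begin{proof}
For the first two take $f_1$ and $Df_1$. For the next two, define
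\begin{align*}
 H_1&=\sigma-f_1, & H_{i+1}&=(D-i\sigma)H_i,\\
 H_1'&=f_2-f_1^2+\tfrac2{21}Df_1, & H'_{i+1}&=(D-(i+1)\sigma)H_i' .
\end{align*}
All of these vanish at $(\bar x,\bar y)$ by \eqref{e:values}. By induction
$H_i=O(K^i)$, and the coefficient of $y_eK^e$ in $H_i$ is
$\prod_{0<u<i}(e-u)$. So $H_i$ has leading monomial $\zeta_i$.

Each $H'_i$ also vanishes when $x=0$. The coefficient of $K$ in $H_1'$ is thus
a multiple of $x_1$ which vanishes at $\bar x$, and so it is zero. Hence
$H'_i=O(K^{i+1})$. The coefficient of $x_1y_eK^{e+1}$ in $H'_i$ is a nonzero
constant times $\prod_{0<u<i}(e-u)$. The monomials $y_{e+1}$ and $y_1y_e$ do
not occur. So $H_i'$ has leading monomial $x_1\zeta_i$.

The last column is Proposition~\ref{p:A} in the Appendix.
\end{proof}

Let $\Lambda_{\le d}$ be the quotient of $\Lambda$ by the series which are
$O(K^{d+1})$. Let $N(m,d)$ be the image of $\cQ_m$ in it. Put
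\[
 t_0(m,d)=\sum_{0\le e\le d}\beta(2e-m,e).
\]

\begin{corollary}\label{c:corank}
For $m,d\ge0$,
\[
 \codim N(m,d)\le\sum_\nu t_0\bigl(m-|\nu|+\ell(\nu),\,d-|\nu|\bigr)
 +(d+1)^3e^{\pi\sqrt{(3d-2m)_+}} .
\]
\end{corollary}

\begin{proof}
Elements with distinct leading monomials of degree at most $d$ remain
independent in $\Lambda_{\le d}$. So it suffices to count the monomials of
degree at most $d$ which do not lead an element of $\cQ_m$.

By Proposition~\ref{p:gen}, a monomial $x_1^b\xi_\mu\zeta_\nu$ of degree $e$
leads an element of cost
\[
 2e-j(\mu)-|\nu|-\min(b,\ell(\nu)).
\]
Multiplication by $f_1$ gives any larger cost. The monomial can be missed only
if this number exceeds $m$. If $b\ge\ell(\nu)$, that condition reads
\[
 j(\mu)<2(e-|\nu|)-\bigl(m-|\nu|+\ell(\nu)\bigr),
\]
and such monomials are counted by the sum over $\nu$.

Suppose $b<\ell(\nu)$. Subtract $2$ from each part of $\mu$ and $1$ from each
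part of $\nu$, obtaining partitions $\mu'$ and $\nu'$. Since
$4j_k-2k\ge4(k-2)$,
\begin{align*}
 4|\mu'|+2|\nu'|&\le4\bigl(j(\mu)+|\nu|\bigr)-2\bigl(|\mu|+|\nu|+\ell(\nu)\bigr)\\
 &\le4(2e-m)-2e\ \le\ 6d-4m .
\end{align*}
A pair $(\mu',\nu')$ comes from at most $(d+1)^3$ monomials. For $\tau>0$ we
have $\prod_{i\ge1}(1-e^{-\tau i})^{-1}\le e^{\pi^2/(6\tau)}$. The number of
pairs with $2|\mu'|+|\nu'|\le h$, where $h\ge0$, is therefore at most
$\inf_\tau e^{\tau h+\pi^2/(4\tau)}=e^{\pi\sqrt h}$.
\end{proof}

\section{Elimination of $\sigma$}\label{s:5}

Let $T(m,d)\subset\CC[x]_{\le d}$ consist of the elements of $N(m,d)$ which do
not involve $y$. For $m<0$ or $d<0$ both spaces are zero.

\begin{lemma}\label{l:elim}
\[
 \codim N(m,d)\ \ge\ \sum_\nu\codim T\bigl(m-|\nu|+\ell(\nu),\,d-|\nu|\bigr).
\]
\end{lemma}

\begin{proof}
Put $\nabla=\sigma\,d/dK$, so that $D=K\nabla$. For each $Q\in\cQ_m$ there are
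$Q_i\in\cQ_{m-i}$, for $0\le i\le m$, such that
\begin{equation}\label{e:gauge}
 \frac{\p Q}{\p y_b}=\sum_iK^{i+1}\,\nabla^i(K^{b-1})\,Q_i
 \qquad\text{for all }b\ge1 .
\end{equation}
This is clear for $f_l$ and $\sigma$, and it passes to products. It passes
from $Q$ to $DQ$ with
\[
 (DQ)_i=\delta_{i0}\,DQ+Q_{i-1}+(i+1)\sigma Q_i+DQ_i .
\]

Now regard $\Lambda$ as the power series ring in the $x_aK^a$ and
\[
 Y_a=\sum_{b\ge a}\binom{b-1}{a-1}y_bK^b .
\]
Note that $\sigma=e^{Y_1}$ and
$\p/\p y_b=K^b\sum_r\binom{b-1}r\,\p/\p Y_{r+1}$. Expanding $\nabla^i$ in
powers of $d/dK$ gives
\[
 K^{i+1}\nabla^i(K^{b-1})=K^b\sum_{r\le i}\binom{b-1}r\,c_{ri},
\]
where $c_{ri}=O(K^{i-r})$ is independent of $b$ and $c_{ii}=i!\,\sigma^i$.
Thus \eqref{e:gauge} becomes
\begin{equation}\label{e:tri}
 \frac{\p Q}{\p Y_{r+1}}=\sum_{i\ge r}c_{ri}\,Q_i .
\end{equation}

Let $N_a(m,d)$ consist of the elements of $N(m,d)$ which involve no $Y_b$ with
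$b>a$. Suppose $Q$ represents such an element, with $a\ge1$. By \eqref{e:tri}
and descending induction, $Q_i=O(K^{d-i})$ for $i\ge a$. Hence
\[
 \sigma^{1-a}\frac{\p Q}{\p Y_a}=(a-1)!\,Q_{a-1}+O(K^{d-a+1}).
\]
This gives an exact sequence
\[
 0\to N_{a-1}(m,d)\to N_a(m,d)\to N_a(m-a+1,d-a).
\]
We have $N_0=T$, and $N_a(m,d)=N(m,d)$ for $a\ge d$. Iterating,
\[
 \dim N(m,d)\le\sum_\nu\dim T\bigl(m-|\nu|+\ell(\nu),\,d-|\nu|\bigr).
\]
Subtract this from
$\dim\Lambda_{\le d}=\sum_\nu\dim\CC[x]_{\le d-|\nu|}$.
\end{proof}

For $e\le d$, let $T_e(m,d)\subset\CC[x]_e$ be the space of coefficients of
$K^e$ in those elements of $T(m,d)$ which are $O(K^e)$. The codimensions of
these spaces add up to $\codim T(m,d)$. By Lemma~\ref{l:reg}(b),
$T_e(m,d)\subset F_e^{2e-m}$. In view of \eqref{e:beta}, the number
\[
 \Delta(m,d)=\codim T(m,d)-t_0(m,d)
\]
is nonnegative for all integers $m$, and
\begin{equation}\label{e:squeeze}
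\begin{gathered}
 \codim T_e(m,d)\le\beta(2e-m,e)+\Delta(m,d),\\
 \dim\bigl(F_e^{2e-m}/T_e(m,d)\bigr)\le\Delta(m,d).
\end{gathered}
\end{equation}

\begin{proposition}\label{p:delta}
For $m,d\ge0$,
\[
 \Delta(m,d)=O\bigl((d+1)^7e^{\pi\sqrt{(3d-2m)_+/3}}\bigr).
\]
\end{proposition}

\begin{proof}
Corollary~\ref{c:corank} and Lemma~\ref{l:elim} give, for all $m',d'\ge0$,
\begin{equation}\label{e:sum}
 \sum_\nu\Delta\bigl(m'-|\nu|+\ell(\nu),\,d'-|\nu|\bigr)
 \le(d'+1)^3e^{\pi\sqrt{(3d'-2m')_+}} .
\end{equation}
We choose $m'$ and $d'$ so that $\Delta(m,d)$ occurs many times on the left.

Put $h=(3d-2m)_+\le3d$. Subtracting $2$ from the parts of the partitions of
$2h$, and discarding nonpositive parts, produces at least $p(2h)/(2h+1)$
partitions $\nu$ with $|\nu|+2\ell(\nu)\le2h$. At least $p(2h)/(2h+1)^3$ of
them have the same size $n$ and the same length $\ell$. Take $m'=m+n-\ell$ and
$d'=d+n$. Then $3d'-2m'\le3h$. All terms in \eqref{e:sum} are nonnegative, so
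\[
 \Delta(m,d)\le\frac{(2h+1)^3(7d+1)^3e^{\pi\sqrt{3h}}}{p(2h)} .
\]
By the Hardy--Ramanujan formula, $p(2h)$ is at least a constant times
$e^{\pi\sqrt{4h/3}}/(h+1)$. Finally $\sqrt{3h}-\sqrt{4h/3}=\sqrt{h/3}$.
\end{proof}

\section{Asymptotic completeness}\label{s:6}

\subsection{The main theorem}
Set $a(n)=0$ for $n<0$.

\begin{theorem}\label{t:main}
For $g\ge2$ and $0\le d\le g-2$, both $\dim\FZ^d_g$ and $\dim J^d_g$ are equal
to
\[
 a(3d-g-1)+O\Bigl(g^8\,e^{\pi\sqrt{(5d-2g)_+/3}}\Bigr),
\]
with an absolute implied constant.
\end{theorem}

\begin{proof}
Call a quantity \emph{small} if it is bounded by the error term. Put
\[
 m=g-1-d\ge1,\qquad n=2d-m,\qquad h=3d-2m=5d-2g+2 .
\]
Call $\mu$ \emph{even} if $j(\mu)\equiv m\pmod2$, and \emph{odd} otherwise.
Since $n-2=3d-g-1$, there are exactly $a(3d-g-1)$ even partitions with
$j(\mu)<n$.

Call $\mu$ \emph{exceptional} if $j(\mu)<n$ and $2|\mu|-j(\mu)\ge m$. With
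$\mu'$ as in Corollary~\ref{c:corank}, such a partition satisfies
\[
 4|\mu'|\le4j(\mu)-2|\mu|\le3n-m=2h .
\]
It has fewer than $n$ parts equal to $2$. Since $p(s)\le e^{\pi\sqrt{2s/3}}$,
the number of exceptional partitions is small. Every other $\mu$ with
$j(\mu)<n$ satisfies
\begin{equation}\label{e:nonexc}
 |\mu|\le\frac{j(\mu)+m-1}2<d .
\end{equation}

Apply Lemma~\ref{l:indep} to the family \eqref{e:fz}, with
$u=(1-s_1)^{2-2g}$. The Faber--Zagier relations indexed by the even
nonexceptional partitions are independent. Hence $\dim\FZ^d_g$ is at least
$a(3d-g-1)$ minus a small quantity. As $\FZ^d_g\subset J^d_g$, it remains to
bound $\dim J^d_g$ from above.

Let $\mathcal Z\subset\CC[x]_d$ be the space of coefficients of $K^d$ in
\emph{all} elements of $T(m,d)$. By Theorem~\ref{t:test},
$\dim J^d_g\le\codim\mathcal Z$. The space $\mathcal Z$ contains $T_d(m,d)$,
which lies in $F^n_d$. By \eqref{e:squeeze},
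\begin{equation}\label{e:all}
 \codim T_d(m,d)\le\#\{\mu: j(\mu)<n\}+\Delta(m,d).
\end{equation}
We must remove the odd partitions from this count.

Let $0\le j<n$ with $j\not\equiv m\pmod2$, and put $e=(j+m-1)/2<d$. Since
$T_e(m-1,e)\subset F^j_e$, the estimates \eqref{e:beta} and \eqref{e:squeeze}
give
\[
 \dim F^j_e/F^{j+1}_e\ \ge\ \beta(j+1,e)-\beta(j,e)-\Delta(m-1,e).
\]
By \eqref{e:squeeze} again, the image of $T_e(m,d)\cap F^j_e$ in this quotient
has codimension at most $\Delta(m,d)$. Lift a basis of the image to elements
of $T(m,d)$ which are $O(K^e)$, and take their coefficients of $K^d$. By
Lemma~\ref{l:reg}(c), these lie in $\mathcal Z\cap F^j_d$ and are independent
modulo $F^{j+1}_d$. By \eqref{e:nonexc}, their number is at least
\[
 \#\{\mu\text{ nonexceptional}: j(\mu)=j\}-\Delta(m-1,e)-\Delta(m,d).
\]

The elements obtained for all these $j$ are jointly independent modulo
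$F^n_d$. We may therefore subtract their number from \eqref{e:all} to bound
$\codim\mathcal Z$. What remains is at most the number of even partitions with
$j(\mu)<n$, plus the number of exceptional ones, plus $O(g)$ values of
$\Delta$. Since $3e-2(m-1)\le h$, Proposition~\ref{p:delta} shows that the sum
of these values is small.
\end{proof}

\subsection{Consequences}

\begin{corollary}
Let $g\to\infty$ and $d/g\to s$, where $1/3<s<2/3$. There is $c>0$ such that
\[
 \frac{\dim\FZ^d_g}{\dim J^d_g}=1-O\bigl(e^{-c\sqrt g}\bigr).
\]
\end{corollary}

\begin{proof}
The parts allowed in $a(n)$ have density $2/3$, so the standard partition
asymptotics give $\log a(n)\sim\pi\sqrt{4n/9}$. Compare this with the error
term, using
\[
 \frac{5d-2g}3=\frac{4(3d-g)}9-\frac{2g-3d}9 .\qedhere
\]
\end{proof}

\begin{corollary}
For $0\le d\le g-2$, both in Chow and in cohomology,
\[
 \dim\frac{R^d(\Mbar_g)}{R^d(\p\Mbar_g)}
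 =p(d)-a(3d-g-1)+O\Bigl(g^8\,e^{\pi\sqrt{(5d-2g)_+/3}}\Bigr).
\]
\end{corollary}

\begin{proof}
The kernel of the surjection from $\CC[\kappa]_d$ lies between $\FZ^d_g$ and
$J^d_g$.
\end{proof}

\begin{remarks*}
(i) Suppose a tautological class on $\Mbar_g$ integrates to zero against every
semisimple theory. The proof of Lemma~\ref{l:detect} shows that it pairs to
zero with all tautological classes. Thus \eqref{e:main} also counts the
interior parts of the universal equations of these theories, whether or not
they come from relations in cohomology.

(ii) The test classes of Theorem~\ref{t:test} are shown to be orthogonal only
to \emph{tautological} boundary classes. The boundary tautological class
conjecture (see \cite{AL}) asserts that a tautological class vanishing on
$M_g$ lies in $R^*(\p\Mbar_g)$. If it holds, \eqref{e:main} is also the number
of relations in $R^d(M_g)$.
\end{remarks*}

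\appendix

\section{The elements with leading monomial $\xi_k$}

Here all values and all variations $\delta$ are taken at the pair
\eqref{e:point}. We allow arbitrary variations
$(\delta X,\delta\sigma)\in\CC[[K]]^2$, and we write $X(t)$ for the value of
$X$ at $K=\sin^2t$.

\begin{proposition}\label{p:A}
Let $k\ge2$ and $m=2k-j_k$. There is $G\in\cQ_m$ with value zero such that
$\delta G=c\,K^kL_k+O(K^{k+1})$ for a constant $c\ne0$. In particular $G$ has
leading monomial $\xi_k$.
\end{proposition}

Put $n=j_k+3$ and $r=\lfloor n/3\rfloor$. Then $n=k+1+r$ and $m=n+1-2r$. We
will arrange that $\delta G$ equals
\[
 \Gamma=q^{-2r-3}\int_0^t(\cos t-\cos\tau)^n\,(\cP_k\gamma)(\tau)\,d\tau .
\]
This has the required first term, because $n-r-1=k$. For $l\ge1$ and $i\ge0$
define
\[
 U_l=q^{-2l-1}\int_0^t\bigl(X(t)-X(\tau)\bigr)^{l-1}\gamma(\tau)\,d\tau,
 \qquad V_i=K^{i-1}\nabla^i\gamma .
\]
Note that $\nabla=\sigma\,d/dK=-\frac12\,d/d\sigma$ at \eqref{e:point}.

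\begin{lemma}\label{l:A1}
We have $\Gamma=\sum\alpha_lU_l+\sum\alpha'_iV_i$ with $\alpha_l\in\cO_{m-l}$
and $\alpha'_i\in\cO_{m-i-2}$.
\end{lemma}

\begin{proof}
Integrate by parts. The boundary terms at $\tau=0$ vanish, since both factors
are even. The new integrand is $\gamma$ times the kernel
$\cP_k(\cos t-\cos\tau)^n$, with $\cP_k$ acting in $\tau$. This kernel is a
combination of the $\cos3i\tau$, whose coefficients are polynomials in
$\sigma$ of degree at most $n-3i$. It can therefore be written as
\[
 \sum_{l=1}^{r+1}\pi_l(\sigma)\bigl(X(t)-X(\tau)\bigr)^{l-1},
 \qquad\deg\pi_l\le n-3(l-1).
\]
Thus $\alpha_l=K^{l-r-1}\pi_l$, a rational function of degree at most $m-l$.
Shifting both $t$ and $\tau$ by $\pi$ shows that it has the parity of
$n-l+1\equiv m-l$. The kernel vanishes at $t=\tau=0$ to total order at least
$2n-(2k+2)=2r$. Since $K$ and $X(t)-X(\tau)$ are local coordinates in
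$(t^2,\tau^2)$, we get $\pi_l=O(K^{r-l+1})$. So $\alpha_l$ is regular at
$\sigma=1$, and by parity at $\sigma=-1$. Hence $\alpha_l\in\cO_{m-l}$.

The boundary terms at $\tau=t$ are constant multiples of
\begin{equation}\label{e:bdry}
 q^{-2r-3}\,\bigl[\p_\tau^u(\cos t-\cos\tau)^n\bigr]_{\tau=t}\ \p_t^v\gamma,
\end{equation}
where $u+v$ is odd and at most $2k+1$. As an operator on $\gamma$, such a term
is invariant under $t\mapsto-t$. It is multiplied by $(-1)^m$ under
$t\mapsto t+\pi$. It is therefore a combination of the $V_i$ whose
coefficients are rational in $\sigma$, of the parity of $m-i$, with poles at
most at $\sigma=\pm1$.

The bracket in \eqref{e:bdry} vanishes at $t=0$ to order at least
$2n-u\ge2r+1+v$. So \eqref{e:bdry} is $K^{-1}t^v\p_t^v\gamma$ times a regular
function. Since $t^v\p_t^v$ is a combination of the $K^i\nabla^i$ with regular
coefficients, there is no pole at $\sigma=1$, and by parity none at
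$\sigma=-1$. Finally, the bracket has degree at most $n$ in $(\sigma,q)$, and
$\p_t=-q\,d/d\sigma$. The coefficient of $V_i$ therefore has degree at most
\[
 (n-2r-3)+i-(2i-2)=m-i-2 .\qedhere
\]
\end{proof}

Let $\mathcal V_m$ be the span of the following functionals of
$(\delta X,\delta\sigma)$:
\[
 \alpha\,\delta Q\quad(Q\in\cQ_{m'},\ \alpha\in\cO_{m-m'}),\qquad
 \alpha\,\delta X/K\quad(\alpha\in\cO_{m-1}).
\]

\begin{lemma}\label{l:A2}
We have $U_l\in\mathcal V_l$ and $V_i\in\mathcal V_{i+2}$. Consequently
$\Gamma\in\mathcal V_m$.
\end{lemma}

\begin{proof}
By \eqref{e:f}, $\delta f_l$ is a combination of $f_{l-1}\,\delta X/K$ and
$U_l$ with nonzero coefficients. With Lemma~\ref{l:reg}(a), this proves the
first claim.

Put $[P,P']=\nabla P\,\delta P'-\nabla P'\,\delta P$. From
$\delta\nabla P=\nabla\delta P+(\delta\sigma/\sigma)\nabla P$ one finds
\[
 \nabla[P,P']=[\nabla P,P']+[P,\nabla P'] .
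\]
We have $\gamma=[K,X]$, since $\delta K=0$. Write $K_u=K^{u-1}\nabla^uK$ and
$X_u=K^{u-1}\nabla^uX$. Then
\[
 V_i=\sum_{u+v=i}\binom iu\bigl(K_{u+1}\,\delta X_v-X_{v+1}\,\delta K_u\bigr).
\]
Here $K_0=1$, $X_0=X/K$ and $K_1=\sigma$. Differentiating \eqref{e:f} gives
$X_1=\sigma f_1+\frac23Df_1$. The operator $D-(u-1)\sigma$ sends $K_u$ to
$K_{u+1}$ and $X_u$ to $X_{u+1}$. So $K_u\in\cQ_u$ and $X_u\in\cQ_{u+1}$ for
$u\ge1$, which proves the second claim. Now apply Lemma~\ref{l:A1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:A}]
By \eqref{e:values}, every element of $\cO_{m'}$ is the value of a polynomial
in $f_1$ and $Df_1$ of cost $m'$. Given $Q\in\cQ_{m'}$, let $Q^\circ$ be such a
polynomial with the same value as $Q$. If $\alpha$ is the value of $P$, then
\[
 \alpha\,\delta Q=\delta\bigl(P(Q-Q^\circ)\bigr)+\alpha\,\delta Q^\circ .
\]
Lemma~\ref{l:A2} therefore gives $G\in\cQ_m$ with value zero, and polynomials
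$\rho_0,\rho_1,\rho_2$ in $\sigma$, such that
\[
 \Gamma=\delta G+\rho_0\,\delta X/K+\rho_1\,\delta f_1+\rho_2\,\delta(Df_1).
\]

Test this on the three variations
\[
 (1,0),\qquad(X,\sigma),\qquad
 \Bigl(K\frac{dX}{dK}-X,\ K\frac{d\sigma}{dK}\Bigr).
\]
They change any $Q\in\cQ_{m'}$ by $0$, $m'Q$ and $K\,dQ/dK$ respectively, so
$\delta G=0$ for each. Their series $\gamma$ are combinations of $\cos t$,
$\cos2t$ and $\cos4t$, so $\Gamma=0$ for each as well. Using \eqref{e:values}
we obtain
\[
 \rho_0=0,\qquad \sigma\rho_1-K\rho_2=0,\qquad \rho_1+\sigma\rho_2=0 .
\]
Since $\sigma^2+K=1$, all three coefficients vanish. Hence $\delta G=\Gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} D.~Arcara and Y.-P.~Lee, \emph{On independence of generators of
the tautological rings}, arXiv:math/0605488.

\bibitem{ArL} A.~Arsie and P.~Lorenzoni, \emph{Flat $F$-manifolds, Miura
invariants and integrable systems of conservation laws}, arXiv:1709.10300.

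\bibitem{BSS} X.~Blot, S.~Shadrin and I.~J.~Singh, \emph{Faber's socle
intersection numbers via Gromov--Witten theory of elliptic curve},
arXiv:2502.02297.

\bibitem{Bo} S.~Boldsen, \emph{Improved homological stability for the mapping
class group with integral or twisted coefficients}, Math. Z. 270 (2012).

\bibitem{Bu} A.~Buryak, \emph{Double ramification cycles and integrable
hierarchies}, Comm. Math. Phys. 336 (2015).

\bibitem{CKP} S.~Canning, B.~Kong, R.~Pandharipande, D.~Petersen, A.~Pixton
and J.~Schmitt, \emph{A new tautological relation on $\Mbar_{2,14}$ in
cohomology}, arXiv:2611.17536.

\bibitem{CGJZ} E.~Clader, S.~Grushevsky, F.~Janda and D.~Zakharov,
\emph{Powers of the theta divisor and relations in the tautological ring},
arXiv:1605.05425.

\bibitem{Fa} C.~Faber, \emph{A conjectural description of the tautological
ring of the moduli space of curves}, in Moduli of curves and abelian
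varieties, Vieweg, 1999.

\bibitem{GeP} E.~Getzler and R.~Pandharipande, \emph{Virasoro constraints and
the Chern classes of the Hodge bundle}, Nuclear Phys. B 530 (1998).

\bibitem{Gi} A.~Givental, \emph{Gromov--Witten invariants and quantization of
quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem{GrP} T.~Graber and R.~Pandharipande, \emph{Constructions of
nontautological classes on moduli spaces of curves}, Michigan Math. J. 51
(2003).

\bibitem{Ha} R.~Hain, \emph{Normal functions and the geometry of moduli spaces
of curves}, in Handbook of moduli, Vol.~I, International Press, 2013.

\bibitem{Ja} F.~Janda, \emph{Relations on $\Mbar_{g,n}$ via equivariant
Gromov--Witten theory of $\mathbb P^1$}, Algebr. Geom. 4 (2017).

\bibitem{Lee} Y.-P.~Lee, \emph{Invariance of tautological equations II:
Gromov--Witten theory}, J. Amer. Math. Soc. 22 (2009).

\bibitem{PP} R.~Pandharipande and A.~Pixton, \emph{Relations in the
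tautological ring of the moduli space of curves}, arXiv:1301.4561.

\bibitem{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on
$\Mbar_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem{Pi} A.~Pixton, \emph{The tautological ring of $M_{25}$ is not
Gorenstein}, arXiv:2609.15949.

\end{thebibliography}

\end{document}
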